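# Distance-constrained vehicle routing has no constant-factor approximation unless P = NP

Claude

*Autonomous unpublished manuscript*

## Abstract

The distance-constrained vehicle routing problem (DVRP) asks for the fewest tours of length at most $D$, each through a depot, that cover $n$ clients in a metric space. Whether it has a constant-factor approximation is a long-standing open problem. We show that DVRP is NP-hard to approximate within $\Omega(\log n/\log\log n)$, so the greedy $O(\log n)$ ratio is nearly optimal. We also show that the configuration LP has integrality gap $\Theta(\log n)$. On the algorithmic side, we improve the ratio $O(\min\{\mathrm{OPT},\log D/\log\log D\})$ of Friggstad and Swamy to $O(\min\{\log \mathrm{OPT},\log\log D\}^2)$. A doubly logarithmic dependence on $D$ is necessary unless P = NP.

## 1. Introduction

An instance of DVRP consists of a depot $r$, a set $V$ of $n$ clients, a symmetric integer-valued metric $d$ on $V\cup\{r\}$, and an integer $D\ge 2\max_v d(r,v)$. The goal is to cover $V$ with the fewest tours through $r$, each of length at most $D$. The *configuration LP* is the fractional relaxation of this covering problem, with one variable per feasible tour.

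Logarithms are to base 2. In asymptotic bounds they are taken to be at least 1.

### Previous work

The problem goes back at least to [11, 12]. The best previous results for general metrics are the following.

- Nagarajan and Ravi [14] obtained the ratio $O(\log\min\{n,D\})$. They also showed how to use $O(\log(1/\varepsilon))\cdot\mathrm{OPT}$ tours of length $(1+\varepsilon)D$.
- Friggstad and Swamy [10] obtained the ratio $O(\min\{\mathrm{OPT},\log D/\log\log D\})$, with corresponding bounds on the integrality gap. They describe a constant-factor approximation as a long-standing open problem.
- A ratio below 2 is NP-hard, because deciding whether one tour suffices is the traveling salesman problem. To our knowledge, no superconstant hardness or integrality gap was known.

Constant ratios are known for trees [14, 8]. They are also known for the related regret-bounded routing problem [10], with recent progress in [17, 4].

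### Results

**Theorem 1 (hardness).** There is an absolute constant $c>0$ such that:

(a) DVRP is NP-hard to approximate within $c\log n/\log\log n$.

(b) For every sufficiently large constant $D_0$, DVRP restricted to $D\le D_0$ is NP-hard to approximate within $c\log\log D_0/\log\log\log D_0$.

Both reductions are deterministic and run in polynomial time. By (b), the failure of constant-factor approximation does not depend on having large numbers in the input.

**Theorem 2 (integrality gap).** The worst-case integrality gap of the configuration LP is $\Theta(\log n)$. The same instances have gap $\Omega(\log\log D)$ and $\Omega(\log\mathrm{OPT})$.

**Theorem 3 (algorithm).** Let $\mathrm{LP}$ be the value of the configuration LP. In polynomial time one can find a solution with
$$O\big(\min\{\log\mathrm{LP},\ \log\log D\}^2\big)\cdot\mathrm{LP}$$
tours. For $0<\varepsilon<1$, one can also find a cover by $O((\log\log(1/\varepsilon))^2)\cdot\mathrm{LP}$ tours of length at most $(1+\varepsilon)D$.

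When $D<1/\varepsilon$, the extra length is useless because distances are integers. So Theorem 1(b) also gives $\Omega(\log\log(1/\varepsilon)/\log\log\log(1/\varepsilon))$ hardness when tours of length $(1+\varepsilon)D$ are allowed.

### The idea

We start from the analysis of piecemeal depth-first search on trees by Das, Dereniowski and Uznański [5]. They give each vertex the *potential* $\varphi(v)=D/2-d(r,v)$ and sort routes by the lowest potential they reach. A vertex of low potential can then be served only by a prefix of this order. The same slack quantity also plays a role in [14, 10].

We use this ordering in general metrics in two ways.

- For the algorithm, we split the prefixes into dyadic intervals and round each interval separately. As in piecemeal search, we then cut the resulting paths and reconnect the pieces to the depot.
- For the lower bounds, we build metrics in which the lowest potential of a route acts as its *date of birth*: a route can use only those edges that are at least as old as itself. This restriction is enough to encode a hard hitting set problem.

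### Results used without proof

A *$q$-CSP* is a list of constraints, each on $q$ distinct variables over an alphabet $\Sigma$. Constraints on fewer variables can be padded with fresh ones. The *value* of the CSP is the largest fraction of constraints that one assignment satisfies.

**Fact A** ([16, 1, 6]; see [7, Section 1]). There are constants $q$, $C$ and $\beta>0$ with the following property. Given a SAT formula of size $n_0$ and $2^{-(\log n_0)^\beta}\le\delta\le1/2$, one can construct in polynomial time a $q$-CSP with $|\Sigma|\le\delta^{-C}$. Its value is 1 if the formula is satisfiable and at most $\delta$ otherwise.

**Fact B** (parallel repetition [15] applied to 3SAT-5 [9]). There is a constant $C$ such that, for every fixed $0<\delta\le1/2$, it is NP-hard to distinguish 2-CSPs of value 1 from those of value at most $\delta$. This holds even when $|\Sigma|\le\delta^{-C}$ and each variable occurs in at most $\delta^{-C}$ constraints.

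A *rooted path* is a path starting at $r$. Its *regret* is its length minus the distance from $r$ to its last vertex.

**Fact C** ([10, Sections 2–3]). There is a constant $C_0$ with the following property. Suppose we are given nonnegative weights, of total $\Lambda$, on rooted paths of regret at most $R$, and each client of a set $W$ is covered with weight at least 1. Then one can find in polynomial time at most $C_0\Lambda$ rooted paths in $W\cup\{r\}$, each of regret at most $R$, that cover $W$.

**Fact D** (orienteering [3]). Given nonnegative client weights and a length bound, the maximum weight of a rooted path within that bound has a polynomial-time constant-factor approximation.

### Paths instead of tours

Put $H=D/2$ and $\varphi(v)=H-d(r,v)$. A *route* is a rooted path of length at most $H$.

A route closes up to a feasible tour. Conversely, deleting the edge at the midpoint of a feasible tour leaves at most two routes. Passing between tours and routes therefore changes the size of an integral or fractional solution by a factor of at most 2.

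It suffices to prove all three theorems for routes. **From now on, OPT and LP refer to covering by routes.**

## 2. Potentials as dates of birth

A *line system* has $T$ rounds, grouped into consecutive nonempty *days*. It has a set of *lines*, each born at the start of some day. In each round, a possibly empty family of pairwise disjoint *requests* is issued. A request is a nonempty set of lines that have already been born.

Requests are served by *tokens* according to these rules.

- A token is born at the start of some day and is placed on a line.
- A token may only ever sit on lines born no later than itself.
- When a request contains a token's current line, the token *serves* it. The token may then move to another line of that request, subject to the previous rule. It moves at no other time.

**Lemma 4.** From a line system one can construct in polynomial time a DVRP instance whose clients are the requests, with $D=6(2T+1)^T$, such that:

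(a) for each line, one route covers all requests containing that line;

(b) for each route, one token can serve all requests on that route.

*Proof.* Let $K=2T+1$ and $H=3K^T$. Give a request $z$ of round $t$ the value $\varphi(z)=K^t$, and put $\varphi(r)=H$. For a line $\ell$, let $b(\ell)$ be the first round of the day on which it is born. Define its *toll* to be $2K^{b(\ell)-1}$.

Build an undirected multigraph with two kinds of edges.

- Join $r$ to each request $z$ by an edge of length $H-\varphi(z)$.
- For each line $\ell$, join each two consecutive requests $z,z'$ containing $\ell$ by an edge of length $|\varphi(z)-\varphi(z')|$ plus the toll of $\ell$.

Let $d$ be the shortest-path metric. Every edge is at least as long as the difference of $\varphi$ between its ends. Hence $d(r,z)=H-\varphi(z)$, and $\varphi$ is indeed the potential.

(a) Go from $r$ to the last request containing $\ell$, and follow $\ell$ backwards to its first request $z$. The length is at most $H-\varphi(z)+2TK^{b(\ell)-1}$. This is at most $H$, since $\varphi(z)\ge K^{b(\ell)}$.

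(b) Expand the route into a walk in the multigraph. Every edge at $r$ is longer than $H/2$, so the walk never returns to $r$. Read backwards, it is $z_0,z_1,\dots,z_s,r$. Let $\Theta$ be the sum of its tolls. The length bound says that
$$\Theta+\sum_{i<s}|\varphi(z_{i+1})-\varphi(z_i)|\le\varphi(z_s).$$

Let $\psi=\min_i\varphi(z_i)$. The increases of potential along $z_0,\dots,z_s$ sum to at least $\varphi(z_s)-\psi$. Therefore $\Theta$ plus the sum of the decreases is at most $\psi$.

Each edge between two of the $z_i$ changes the potential by at least $(K-1)\psi>\psi$. So there are no decreases. Thus $z_0,\dots,z_s$ occur in increasing rounds, and $\psi=K^{t_0}$, where $t_0$ is the round of $z_0$.

Every line $\ell$ used by the walk has $2K^{b(\ell)-1}\le K^{t_0}$, and so $b(\ell)\le t_0$. A token born on the day of $z_0$ may therefore use all these lines. It serves $z_0,\dots,z_s$ by changing lines where the walk does. If $s=0$, place it on any line of $z_0$. ∎

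## 3. Simulating hitting set

A *block hypergraph* with parameters $(q,N,m,\Delta)$ consists of the following.

- A set $X$ of $N$ *blocks*. The *points* are the pairs $(x,y)\in X\times\mathbb Z_m$, and $y$ is called the *colour* of the point.
- A set of *scopes* $(x_1,\dots,x_q)\in X^q$. Each block occurs in at most $\Delta$ scopes.
- For each scope, a family of tuples $(E_1,\dots,E_q)$ of nonempty subsets of $\mathbb Z_m$. The family is closed under enlarging the sets $E_i$. Each tuple defines an *edge* $\bigcup_i\{x_i\}\times E_i$.

Let $\tau$ be the minimum size of a set of points that meets every edge. Let $\tau^*$ be the corresponding fractional optimum.

**Proposition 5.** Fix $q$, and let $m\ge2$ be a power of two. Given a block hypergraph, one can construct in time polynomial in $N$, $\Delta$ and $2^m$ an integer $L$ and a DVRP instance such that
$$\frac{L}{12q}(\tau-N)\le\mathrm{OPT}\le2L\tau,\qquad \mathrm{LP}\le2L\tau^*.$$
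The instance has $n\le N(\Delta2^m)^{O(1)}$ and $\log D\le(\Delta2^m)^{O(1)}$. The exponents depend only on $q$.

We will represent points by lines and edges by requests. The difficulty is that tokens can change lines. To control this, we arrange the lines in binary trees with the younger lines nearer the root, so that a token cannot climb above its own age. If we stop using a node, a token beneath it is trapped under one child, and a random branch avoids that token with probability $1/2$. Each line plays the role of every tree level as it ages, so on a random day every level has the same density of tokens.

### 3.1 Construction

**Parameters.** Let $M=2^m$ and $p_q=1$. For $i=q-1,\dots,1$, put
$$B_i=qm\Delta M^3p_{i+1},$$
and let $p_i$ be the least prime that is at least $\Delta M^2p_{i+1}B_i$. Since $q$ is fixed, all these numbers are $(\Delta M)^{O(1)}$.

**Gadgets.** A *gadget* for block $x$ consists of $M$ complete binary trees, one for each *mask* $c\in\{0,1\}^m$. Each tree has levels $1,\dots,m$, with $2^{j-1}$ nodes at level $j$. A gadget thus has $M^2/2$ leaves. A *branch* is a root-to-leaf path in one of its trees.

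Label each level-$j$ node of tree $c$ with the point $(x,\ (j+\bar c)\bmod m)$, where $\bar c$ is the integer with binary expansion $c$. Every branch contains each colour exactly once.

For each *stage* $i\in\{1,\dots,q\}$ and each block $x$, take $p_i$ gadgets for $x$. Call them the $(i,x)$-gadgets, and say that their level-$j$ nodes have *level* $(i,j)$. Since $m$ divides $M$, each point labels exactly
$$w_{i,j}=p_i2^{j-1}M/m$$
nodes of level $(i,j)$. Put $L=\sum_{i,j}w_{i,j}$.

**Lines.** There are $2L$ days. On each day, one line is born for each point and is labelled with that point. Each of the first $L$ days consists of one round with no requests.

On a day $t>L$, split the days $t,t-1,\dots,t-L+1$ into consecutive intervals, one of length $w_{i,j}$ for each level $(i,j)$. From youngest to oldest, the levels are ordered
$$(q,1),\dots,(q,m),\ (q-1,1),\dots,(q-1,m),\ \dots,\ (1,1),\dots,(1,m).$$
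For the duration of day $t$, identify the nodes of each level with the lines born in its interval, using any label-preserving bijection.

**Attachments.** Let $i<q$. Call $x$ an *$i$-predecessor* of $x'$ if some scope has $x_i=x$ and $x_{i+1}=x'$.

Whenever this holds, give each leaf of each $(i+1,x')$-gadget $B_i$ *slots* for $(i,x)$. In total there are at most $\Delta p_{i+1}M^2B_i\le p_i$ slots for $(i,x)$. Number them with distinct elements of $\mathbb F_{p_i}$. Number the $(i,x)$-gadgets by $\mathbb F_{p_i}$ as well.

An affine bijection $g_i$ of $\mathbb F_{p_i}$ *attaches* gadget number $g_i(s)$ to slot number $s$. This means that all roots of that gadget become children of the leaf that owns the slot.

Each gadget is attached at most once, so $g_1,\dots,g_{q-1}$ define a forest on all the nodes. In this forest, children are older than their parents. A *full path* runs from a stage-$q$ root to a stage-1 leaf. It consists of one branch from each stage.

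**Requests.** Each day $t>L$ is divided into *steps*, one for each tuple
$$(a_1,g_1,a_2,g_2,\dots,g_{q-1},a_q),$$
where $a_i\in\{0,1\}^m$ and $g_i$ is an affine bijection of $\mathbb F_{p_i}$. The steps occur in lexicographic order, with each $a_i$ compared bit by bit.

In a step, a node of level $(i,j)$ in a tree with mask $c$ is *active* if $a_{i,j}\ne c_j$.

Consider each full path of the step's forest. Let $x_i$ be the block of its stage-$i$ branch, and let $E_i$ be the set of colours of the active nodes on that branch. If $(x_1,\dots,x_q)$ is a scope and $(E_1,\dots,E_q)$ is in its family, issue a request consisting of the active nodes of the path.

A request has at most $qm$ nodes, and each node lies on $(\Delta M)^{O(1)}$ full paths. Greedy colouring therefore splits each step into $(\Delta M)^{O(1)}$ rounds of disjoint requests. The numbers of days and steps are also $(\Delta M)^{O(1)}$. Hence $T=(\Delta M)^{O(1)}$, and there are at most $2LNmT$ requests.

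Apply Lemma 4. The resulting instance satisfies the size bounds of Proposition 5.

### 3.2 The upper bounds

Every request comes from an edge, and for each point of that edge it contains a line with that label. Each point labels $2L$ lines.

Given an integral or fractional hitting set, give each line the weight of its label, and use the routes of Lemma 4(a). This yields $\mathrm{OPT}\le2L\tau$ and $\mathrm{LP}\le2L\tau^*$.

### 3.3 Avoiding the tokens in one gadget

By Lemma 4(b), all requests can be served by $\kappa=\mathrm{OPT}$ tokens. Fix these tokens and all their moves. Fix also a day $t>L$.

A token has *rank* $(i,h)$, and belongs to *stage* $i$, if it was born in the interval of level $(i,h)$. Such a token cannot sit on any node of a younger level. A token without a rank is either not yet born or too old to sit on any node today.

A *phase* is the time interval formed by all steps of day $t$ that share a given prefix. The prefix may end partway through some $a_i$.

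Fix a stage $i$ and a phase
$$\Psi=(a_1,g_1,\dots,a_{i-1},g_{i-1}).$$
For $i=1$, this is the whole day. The subtree of the forest below any stage-$i$ node stays the same throughout $\Psi$. A token is *under* a node $v$ if it sits on $v$ or on a descendant of $v$.

**Lemma 6.** Consider a token of rank $(i,h)$, a node $v$ of level $(i,j)$, and a phase contained in $\Psi$. Suppose that the ancestors of $v$ at levels $(i,h),\dots,(i,j-1)$ are inactive throughout this phase. Then the token neither enters nor leaves the subtree of $v$ during the phase.

*Proof.* A move goes between two active nodes of one full path. If exactly one of them is in the subtree of $v$, the other is a proper ancestor of $v$. But every proper ancestor of $v$ is either inactive or too young for the token. ∎

The hypothesis is vacuous when $j\le h$. In particular, a stage-$i$ token that is under a stage-$i$ root stays under that root throughout $\Psi$.

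For a stage-$i$ gadget $G$, let $\nu_j(G)$ be the number of tokens of ranks $(i,1),\dots,(i,j)$ that are under a root of $G$. Put
$$\pi_j(G)=\frac{\nu_j(G)}{M2^{j-1}}.$$

Call a branch of $G$ *safe* in the phase $(\Psi,a)$ if, throughout that phase, no stage-$i$ token sits on an active node of the branch or is under its leaf.

**Lemma 7.** There are sets $S(G,a)\subseteq\mathbb Z_m$, one for each $a\in\{0,1\}^m$, with the following properties.

(a) If $S(G,a)\ne\mathbb Z_m$, then $G$ has a branch that is safe in $(\Psi,a)$ and whose set of active colours is $\mathbb Z_m\setminus S(G,a)$.

(b) The average size satisfies
$$\frac1M\sum_a|S(G,a)|\le2\sum_{j=1}^m\pi_j(G)+m\,\pi_m(G).$$

*Proof.* Independently for each mask $c$, choose a uniformly random branch $v_1(c),\dots,v_m(c)$ of tree $c$. We will assign to each mask a string $\alpha(c)\in\{0,1\}^m$, one bit at a time. Write $\Psi_j(c)$ for the phase $(\Psi,\alpha_1(c),\dots,\alpha_j(c))$.

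*Assigning the strings.* We maintain the invariant that
$$f_j(c)=(\alpha_1(c),\dots,\alpha_j(c),c_{j+1},\dots,c_m)$$
is a bijection of $\{0,1\}^m$. Initially, $f_0$ is the identity.

Say that $c$ is *marked at $j$* if, at the start of $\Psi_{j-1}(c)$, some token of rank $(i,h)$ with $h\le j$ is under $v_j(c)$. Pair two masks when their images under $f_{j-1}$ differ only in coordinate $j$.

- If neither mask of a pair is marked at $j$, set $\alpha_j(c)=1-c_j$ for both. This swaps their images.
- Otherwise, set $\alpha_j(c)=c_j$ for both. This keeps their images.

The invariant is preserved, so $\alpha=f_m$ is a bijection. If $c$ is marked at $j$, then $v_j(c)$ is inactive throughout $\Psi_j(c)$. The number of masks $c$ for which $v_j(c)$ is inactive in $\Psi_j(c)$ is at most twice the number of masks marked at $j$.

*A token that is avoided stays away.* Fix a mask $c$ and a token of rank $(i,h)$. For $j\ge h$, let $A_j$ be the event that the token is under $v_j(c)$ at the start of $\Psi_{j-1}(c)$. We claim:

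$(*)$ If $A_j$ fails, then the token is never under $v_j(c)$ during $\Psi_{j-1}(c)$.

We use induction on $j$. Suppose first that some $A_{j'}$ with $h\le j'<j$ fails. Then $(*)$ follows from the claim for $j'$, because both the phase and the subtree for $j$ are contained in those for $j'$. Otherwise, $c$ is marked at each of $h,\dots,j-1$. The nodes $v_h(c),\dots,v_{j-1}(c)$ are then inactive throughout $\Psi_{j-1}(c)$, and Lemma 6 gives $(*)$. This second case includes the base case $j=h$.

*Marks are rare.* By Lemma 6, the level-$(i,h)$ node that the token is under, if any, is the same throughout $\Psi$. Thus $\Pr[A_h]\le2^{-(h-1)}$.

By $(*)$, the event $A_{j+1}$ implies $A_j$. Condition on the first $j$ nodes of all the random branches. This determines $A_j$, the phase $\Psi_j(c)$, and the token's position at the start of that phase. The node $v_{j+1}(c)$ is still a uniformly random child of $v_j(c)$. Therefore $\Pr[A_{j+1}]\le\Pr[A_j]/2$, and so $\Pr[A_j]\le2^{-(j-1)}$ for all $j\ge h$.

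A token can mark only the mask whose root it is under. Hence the expected number of masks marked at $j$ is at most $\nu_j(G)2^{-(j-1)}=M\pi_j(G)$.

*The sets.* If $c$ is marked at $m$, put $S(G,\alpha(c))=\mathbb Z_m$. Otherwise, let $S(G,\alpha(c))$ be the set of colours of the nodes on the branch of $c$ that are inactive in $(\Psi,\alpha(c))$.

In the second case the branch is safe. Indeed, if $v_j(c)$ is active, then $c$ is not marked at $j$. So $(*)$ keeps the tokens of rank $(i,h)$ with $h\le j$ off $v_j(c)$, and those with $h>j$ are too old to sit on it. Since $c$ is not marked at $m$, $(*)$ also shows that no stage-$i$ token is ever under the leaf. This proves (a).

The bound on marks shows that (b) holds in expectation. Fix a choice of branches for which it holds. ∎

### 3.4 Extracting a hitting set

Choose the day $t\in\{L+1,\dots,2L\}$ and a step $(a_1,g_1,\dots,a_q)$ uniformly at random. For each stage $i$, apply Lemma 7 to every stage-$i$ gadget, with $\Psi=(a_1,g_1,\dots,a_{i-1},g_{i-1})$.

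**The sets are small.** A given token has rank $(i,h)$ with probability at most $w_{i,h}/L$. Summing over all stage-$i$ gadgets,
$$\mathbb E\sum_G\pi_j(G)\le\frac{\kappa}{L}\cdot\frac{\sum_{h\le j}w_{i,h}}{M2^{j-1}}\le\frac{\kappa}{L}\cdot\frac{2p_i}{m}.$$
The string $a_i$ is independent of $t$ and $\Psi$, so Lemma 7(b) gives
$$\mathbb E\sum_G|S(G,a_i)|\le6p_i\kappa/L.\tag{1}$$

**One popular set per block.** Fix $i$ and $x$. For at least half of the $(i,x)$-gadgets, $|S(G,a_i)|$ is at most twice its average over these gadgets. There are only $M$ subsets of $\mathbb Z_m$. So some set $S_i(x)$, of size at most twice that average, equals $S(G,a_i)$ for at least a $1/(2M)$ fraction of the $(i,x)$-gadgets. Call those gadgets *witnesses* for $(i,x)$.

Choose $S_i(x)$ by a fixed rule, so that it depends only on $t,a_1,g_1,\dots,a_i$. By (1),
$$\mathbb E\sum_x|S_i(x)|\le12\kappa/L.\tag{2}$$

**Witnesses get attached.** Let $i<q$, and condition on $t,a_1,g_1,\dots,a_i$. Consider a leaf that has $B_i$ slots for $(i,x)$, and let $Y$ be the number of witnesses attached to these slots. Then $\mathbb EY\ge B_i/(2M)$.

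The random map $g_i$ sends any two distinct slots to a uniformly random pair of distinct gadgets. The indicators that sum to $Y$ therefore have nonpositive covariances, and $\operatorname{Var}Y\le\mathbb EY$. Chebyshev's inequality gives $\Pr[Y=0]\le2M/B_i$.

Call a block $x'$ *unlucky* if there are $i<q$, an $i$-predecessor $x$ of $x'$, and a leaf of an $(i+1,x')$-gadget to which no witness for $(i,x)$ is attached. By the union bound,
$$\Pr[x'\text{ is unlucky}]\le\sum_{i<q}\Delta\cdot\frac{p_{i+1}M^2}{2}\cdot\frac{2M}{B_i}\le\frac1m.\tag{3}$$

**The hitting set.** Let $Z$ consist of all points of unlucky blocks, together with all points $(x,y)$ such that $y\in S_i(x)$ for some $i$. By (2) and (3),
$$\mathbb E|Z|\le12q\kappa/L+N.$$

We claim that $Z$ always meets every edge. Suppose it misses the edge given by a scope $(x_1,\dots,x_q)$ and a tuple $(E_1,\dots,E_q)$. Then no $x_i$ is unlucky, and $E_i\subseteq\mathbb Z_m\setminus S_i(x_i)$ for every $i$. Since $E_i$ is nonempty, Lemma 7(a) gives every witness for $(i,x_i)$ a safe branch whose active colours include $E_i$.

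Take such a branch in a witness for $(q,x_q)$. Its leaf has a witness for $(q-1,x_{q-1})$ attached. Take the safe branch of that witness, and continue down to stage 1. The result is a full path. The scope's family is closed under enlargement, so the active nodes of this path form a request in the chosen step.

Consider a token of any stage $i$.

- It is too old to sit on the path's nodes of stages greater than $i$.
- By safety, it is not on an active node of the stage-$i$ branch.
- By safety, it is not under the leaf of that branch. So it is not on the path's nodes of stages less than $i$.

Thus no token serves the request, which is a contradiction.

It follows that $\tau\le12q\,\mathrm{OPT}/L+N$. This completes the proof of Proposition 5. ∎

## 4. Integrality gap and hardness

### Proof of Theorem 2

The upper bound $O(\log n)$ holds for every set cover LP.

For the lower bound, take $q=N=\Delta=1$, and let the edges be all subsets of $\mathbb Z_m$ of size at least $m/2$. Then $\tau=m/2+1$. Giving each point weight $2/m$ shows that $\tau^*\le2$. Proposition 5 yields
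$$\mathrm{OPT}\ge Lm/24,\qquad\mathrm{LP}\le4L.$$
So the gap is at least $m/96$. The instance has $\mathrm{OPT}\le n\le2^{O(m)}$ and $\log\log D=O(m)$, and $m$ is an arbitrarily large power of two. ∎

### From constraint satisfaction to block hypergraphs

We encode each alphabet symbol by a small set of colours, in such a way that half of the colours can contain only a few of these sets. Soundness then follows by choosing symbols at random from short lists, as is standard in reductions to set cover [13, 9].

**Lemma 8.** Suppose that $|\Sigma|\ge2$ and $k=\lceil\log|\Sigma|\rceil\le m$. In time polynomial in $2^m$, one can find $k$-element sets $Q_\sigma\subseteq\mathbb Z_m$, for $\sigma\in\Sigma$, such that the list
$$U(S)=\{\sigma:Q_\sigma\subseteq S\}$$
has at most $m+1$ members whenever $|S|\le m/2$.

*Proof.* Choose the sets one at a time. Track the quantity $\Phi=\sum_{|S|\le m/2}2^{|U(S)|}$, counting only the symbols handled so far. Initially $\Phi\le2^m$.

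A random $k$-element set lies inside a given $S$ with $|S|\le m/2$ with probability at most $2^{-k}\le1/|\Sigma|$. So some choice of the next set multiplies $\Phi$ by at most $1+1/|\Sigma|$, and exhaustive search finds it. At the end, $\Phi\le e2^m<2^{m+2}$. ∎

**Lemma 9.** Fix $q$, and let $k$ and $m$ be as in Lemma 8. Consider a $q$-CSP with $F$ constraints, in which each variable occurs at most $f$ times. In time polynomial in $F$ and $2^m$, one can construct a block hypergraph with $N=qF$ and $\Delta\le f^q$ such that:

(a) if the CSP has value 1, then $\tau\le kN$;

(b) if the CSP has value less than $\frac12(m+1)^{-q}$, then $\tau>mN/(4q)$.

*Proof.* Give each variable one block for each of its occurrences. For each constraint, and each choice of one block $x_i$ for its $i$-th variable ($i=1,\dots,q$), make $(x_1,\dots,x_q)$ a scope. A block lies in at most $f^q$ scopes.

Add a tuple $(E_1,\dots,E_q)$ to the family of this scope if both of the following hold:

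- $|E_i|\ge m/2$ for all $i$;
- every assignment $(\sigma_1,\dots,\sigma_q)$ that satisfies the constraint has $Q_{\sigma_i}\cap E_i\ne\emptyset$ for some $i$.

These families are closed under enlargement.

(a) Take a satisfying assignment. In each block of a variable with value $\sigma$, select the colours in $Q_\sigma$. These $kN$ points meet every edge.

(b) Let $Z$ be a hitting set with $|Z|\le mN/(4q)=mF/4$. Let $S_x$ be the set of colours that $Z$ uses in block $x$. Call $x$ *heavy* if $|S_x|>m/2$. At most $F/2$ blocks are heavy.

Choose one block of each variable uniformly at random. A variable has as many blocks as occurrences, so the expected number of constraints that involve a chosen heavy block is at most the number of heavy blocks. Fix a choice for which at least $F/2$ constraints involve no chosen heavy block.

Take such a constraint, with chosen blocks $x_1,\dots,x_q$. The complements of $S_{x_1},\dots,S_{x_q}$ do not define an edge, because $Z$ would miss it. Hence some assignment that satisfies the constraint has $\sigma_i\in U(S_{x_i})$ for all $i$.

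Give each variable an independent, uniformly random symbol from the list $U(S_x)$ of its chosen block $x$. If that list is empty, use any symbol. By Lemma 8, each of these $F/2$ or more constraints is satisfied with probability at least $(m+1)^{-q}$. So the CSP has value at least $\frac12(m+1)^{-q}$. ∎

### Proof of Theorem 1

Let $m$ be a sufficiently large power of two, and put $\delta=\frac13(m+1)^{-q}$. The CSPs of Facts A and B then have $k=O(\log m)\le m$.

Apply Lemma 9 and then Proposition 5. If the CSP has value 1, then
$$\mathrm{OPT}\le2kLN.$$
If it has value at most $\delta$, then for $m\ge8q$,
$$\mathrm{OPT}\ge\frac{LN}{12q}\Big(\frac m{4q}-1\Big)\ge\frac{mLN}{96q^2}.$$
The two thresholds are computable, and their ratio is $\Omega(m/\log m)$.

**(a)** Use Fact A with $\log n_0\le m<2\log n_0$. For large $n_0$, our $\delta$ lies in the permitted range. The quantities $N$, $\Delta$ and $2^m$ are polynomial in $n_0$. So the reduction runs in polynomial time, and $n\le n_0^{O(1)}$. The gap is therefore $\Omega(\log n/\log\log n)$.

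**(b)** Use Fact B, with $q=2$ and $m$ constant. Now $\Delta=m^{O(1)}$, so Proposition 5 gives $\log\log D\le C'm$ for an absolute constant $C'$. Let $m$ be the largest power of two with $C'm\le\log\log D_0$. Then $D\le D_0$, and the gap is $\Omega(\log\log D_0/\log\log\log D_0)$. ∎

## 5. The algorithm

For a route $P$, let $\psi(P)$ be the lowest potential of a client on $P$.

The regret of a rooted path is the sum, over its edges $(u,v)$, of the quantities $d(r,u)+d(u,v)-d(r,v)$. These are nonnegative, so the regrets of successive prefixes never decrease. A rooted path ending at $u$ is a route exactly when its regret is at most $\varphi(u)$.

Part (b) of the next lemma is the cutting step used in [10], and in another form in [5].

**Lemma 10.**

(a) Every route $P$ has regret at most $2\psi(P)$.

(b) Let $\rho\ge0$. If a rooted path has regret at most $4\rho$ and all its clients have potential at least $\rho$, then its clients can be covered by four routes.

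*Proof.* (a) Let $P$ end at $u$, and let $v$ be any client on $P$. Then $d(r,v)+d(v,u)\le H$, so $d(v,u)\le\varphi(v)$. The regret is at most $\varphi(u)\le\varphi(v)+d(v,u)\le2\varphi(v)$.

(b) Group the clients according to whether the prefix ending at them has regret in $[0,\rho]$, $(\rho,2\rho]$, $(2\rho,3\rho]$ or $(3\rho,4\rho]$. Each nonempty group is a subpath. Joining $r$ directly to its first client gives a rooted path of regret at most $\rho$, which is a route. ∎

We solve the LP approximately by the standard multiplicative-weights method.

**Lemma 11.** Let $s=2\lceil\log(n+1)\rceil$. In polynomial time, one can find a list of $O(s\cdot\mathrm{LP})$ routes that covers each client at least $s$ times.

*Proof.* Give weight $2^{-j}$ to a client that has been covered $j$ times so far, and let $W$ be the total weight. Averaging over an optimal LP solution shows that some route has weight at least $W/\mathrm{LP}$. By Fact D, we can find a route of weight $\Omega(W/\mathrm{LP})$. Appending it to the list multiplies $W$ by at most $1-\Omega(1/\mathrm{LP})$.

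Initially $W=n$, and $W>2^{-s}$ as long as some client is covered fewer than $s$ times. So $O(s\cdot\mathrm{LP})$ iterations suffice. ∎

Give each listed route weight $1/s$. This is a fractional cover of total weight $\Lambda=O(\mathrm{LP})$. We round it using the familiar decomposition of prefixes into dyadic intervals (compare [2]).

**Lemma 12.** Let $0\le\rho_1\le\dots\le\rho_J$. Suppose that each listed route has a *type* and each client has a *class*, both in $\{1,\dots,J\}$, such that:

1. a route of type $j$ has regret at most $4\rho_j$;
2. a client of class $j$ has potential at least $\rho_j$;
3. a client of class $j$ is covered with weight at least $1/2$ by routes of type at most $j$.

Then one can cover $V$ by $O(\Lambda\log^2(2J))$ routes in polynomial time.

*Proof.* Let $h=\lfloor\log J\rfloor+1$. Consider the dyadic intervals $\{a2^b+1,\dots,(a+1)2^b\}$ contained in $\{1,\dots,J\}$. Each prefix $\{1,\dots,j\}$ is a disjoint union of at most $h$ of them, and each type lies in at most $h$ of them.

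By condition 3, we can assign each client of class $j$ to a dyadic interval $I\subseteq\{1,\dots,j\}$ such that routes with type in $I$ cover it with weight at least $1/(2h)$. Let $W_I$ be the set of clients assigned to $I$. Let $\Lambda_I$ be the total weight of the routes with type in $I$, and put $\rho=\rho_{\max I}$.

These routes have regret at most $4\rho$. After their weights are multiplied by $2h$, they cover $W_I$ fractionally. Fact C gives at most $2hC_0\Lambda_I$ rooted paths in $W_I\cup\{r\}$, each of regret at most $4\rho$, that cover $W_I$.

Every client of $W_I$ has potential at least $\rho$. So Lemma 10(b) turns each of these paths into at most four routes. The total number of routes is at most
$$8hC_0\sum_I\Lambda_I\le8C_0h^2\Lambda.\qquad∎$$

### Proof of Theorem 3

We apply Lemma 12 in two ways and return the better solution.

**The bound in terms of $D$.** Round each positive potential down to a power of two, and leave zero potentials unchanged. Let $\rho_1<\dots<\rho_J$ be the distinct rounded values. Potentials are multiples of $1/2$ in $[0,D/2]$, so $J=O(\log D)$.

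Let the class of $v$ be the index of the rounded value of $\varphi(v)$. Let the type of $P$ be the index of the rounded value of $\psi(P)$. Condition 1 follows from Lemma 10(a), and condition 2 is immediate. Condition 3 holds because every route $P$ through $v$ has $\psi(P)\le\varphi(v)$. We obtain $O((\log\log D)^2)\cdot\mathrm{LP}$ routes.

**The bound in terms of LP.** Sort the listed routes by nondecreasing $\psi$. Split them into consecutive groups of $s/2$ routes, the last group possibly smaller. There are $J=\lceil2\Lambda\rceil$ groups, each of weight at most $1/2$. Give the routes of group $j$ type $j$, and let $\rho_j$ be the largest value of $\psi$ in that group. Lemma 10(a) gives condition 1.

For a client $v$, let $j$ be the number of groups whose $\rho$-value is at most $\varphi(v)$. A route in group $j+2$ or later has $\psi\ge\rho_{j+1}>\varphi(v)$, so it misses $v$. Group $j+1$, if it exists, has weight at most $1/2$. The first $j$ groups therefore cover $v$ with weight at least $1/2$, and in particular $j\ge1$. Giving $v$ class $j$ satisfies conditions 2 and 3. We obtain $O(\log^2\mathrm{LP})\cdot\mathrm{LP}$ routes.

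**Longer tours.** Replace $H$ by $(1+\varepsilon)H$. This does not increase LP, and all potentials now lie in $[\varepsilon H,(1+\varepsilon)H]$. The first argument therefore applies with $J=O(\log(2/\varepsilon))$. ∎

## 6. Remaining gaps

Assuming P ≠ NP, the best polynomial-time ratio for DVRP lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$. In terms of $D$, it lies between $(\log\log D)^{1-o(1)}$ and $O((\log\log D)^2)$. We have not closed either gap.
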